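# Quantum Chemistry with an Almost Linear Number of Gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** The long range of the Coulomb interaction has kept the cost of simulating electrons on a quantum computer well above linear in the system size. For $\eta$ electrons at fixed density and resolution, the best published gate count in any basis is $\eta^{5/3+o(1)}$ per unit time. This article lowers it to $\eta^{1+o(1)}$ on a finite-difference grid, where the exponent is optimal, and to $\eta^{7/6+o(1)}$ in the plane wave dual basis. The bounds hold for every antisymmetric input state and count ordinary one- and two-qubit gates. The algorithm gives each electron its own clock registers. Its time step is then controlled by second differences of the pair interaction, and not by the size of the potential or the electric field.

**Contents.** 1. Introduction and historical overview. 2. Electrons on a grid. 3. The simulation algorithm. 4. Error and computational complexity. 5. Summary and outlook. A. Coulomb sums in a circuit. B. Second differences of the kernels.

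## 1 Introduction and historical overview

How many gates does it take to simulate a piece of matter? For short-range lattice models, Haah et al. [1] showed that the cost is essentially proportional to the volume. For electrons this has not been known, because every charge acts on every other.

The review of Cao et al. [2] traces the problem up to 2018. By then the plane wave dual basis had made the potential diagonal [3]. The interaction picture had given gate counts of $\widetilde O(N^{8/3}/\eta^{2/3})$ in second quantization [4] and $\widetilde O(\eta^{8/3}N^{1/3})$ in first quantization [5], for $\eta$ electrons and $N$ basis functions at fixed density. The second bound, sublinear in $N$, is the high point of that review. Both are at least quadratic in the size of the system.

Later progress came from sharper analyses of product formulas [6–8]. Berry et al. [9] combined the error bound of Low et al. [8] with a quantum fast multipole method. For grid spacing $h$, time $t$ and error $\epsilon$, they obtained

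$$
t\left(\eta^{5/3}h^{-1}+\eta h^{-2}\right)(\eta Nt/\epsilon)^{o(1)} \tag{1}
$$

gates. Günther and Harrow [10] recently matched the exponent $5/3$ with atomic orbitals, and asked whether further improvement is possible. For ground state energies, Dutkiewicz et al. [11] reduced the effective block-encoding normalization to $O(\eta h^{-3/2}+\eta^{3/2}h^{-1})$, but each query still acts on all $\eta$ registers.

We show that the exponent $5/3$ can be lowered, for finite differences all the way to one. The table gives gate counts per unit time at fixed density and resolution, without subpolynomial factors.

| Year | Method | Gates |
|---|---|---|
| 2018 | Interaction picture, first quantization [5] | $\eta^{3}$ |
| 2018 | Interaction picture, second quantization [4] | $\eta^{2}$ |
| 2021 | Product formulas, plane waves [6, 7] | $\eta^{2}$ |
| 2023–2026 | Product formulas, grids and atomic orbitals [8–10] | $\eta^{5/3}$ |
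| This work | Plane wave dual basis, or the Hamiltonian of Ref. [9] | $\eta^{7/6}$ |
| This work | Finite-difference grid | $\eta$ |

Several ingredients are borrowed:

- We work in the interaction picture [4] and match its Magnus expansion, as do Sharma and Tran [12] and Bosse et al. [13].
- Averaging fast oscillations over random times goes back to Poulin et al. [14]. Sorted time registers in superposition appear in Kieferová et al. [15].
- Rajabzadeh Dizaji et al. [16] confine ancillas by phase kicks, also at high order. Extrapolation and commutator formulas are standard tools [17].
- Our remainder formula follows Childs et al. [6], and our Coulomb sums use sorting networks as in Ref. [9].
- The halving recursion of Section 3.3 adapts a classical device for online convolutions [18].

The new elements are the use of independent clocks for all electrons at once, an almost linear circuit for the resulting sequence of hops, the cancellation of its errors to any order, and a commutator bound in which the field does not appear.

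Section 2 defines the Hamiltonians and states the result. Section 3 builds the circuit, Section 4 bounds its error, and Section 5 discusses what remains open. The appendices supply the two facts about the Coulomb kernel that are needed. Each technical chapter closes with a glossary.

## 2 Electrons on a grid

### 2.1 Basics of the discretized Hamiltonian

We use atomic units and first quantization. Each electron has a register holding a spin $\sigma$ and a site $x\in\{0,\dots,L-1\}^3$. There are $N=L^3$ sites with spacing $h$. The boundary is either periodic or a hard wall, in which case hops that leave the grid are omitted. Up to an additive constant,

$$
H=\sum_iT_i+D,\qquad T_i=\sum_{d\in\mathcal D}J_{|d|}S_i^d,\qquad D=\sum_iU(x_i)+\sum_{i<j}v(x_i,x_j). \tag{2}
$$

Here $S_i^d$ shifts electron $i$ by $d$, and $\mathcal D$ is the set of integer vectors along a coordinate axis with $1\le|d|\le w$. The $\zeta$ nuclei, with integer charges $Z_l$, produce $U(x)=-\sum_lZ_l\,v(x,\vec R_l)$.

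Throughout, $M\ge2$ is an upper bound on $\eta,\zeta,N,Z_l,h,1/h,t$ and $1/\epsilon$. Nuclear coordinates, in grid units, lie in $[0,L)$ and are multiples of a power of two that is at least $1/M$.

**Kinetic energy.** Central finite differences of half-width $w\le\operatorname{polylog}M$ give

$$
J_r=\frac{(-1)^r\,(w!)^2}{h^2r^2(w-r)!\,(w+r)!}.
$$

The plane wave kinetic energy, for odd $L$ and a periodic boundary, has $w=(L-1)/2$ and

$$
J_r=\frac{(-1)^r\pi^2\cos(\pi r/L)}{h^2L^2\sin^2(\pi r/L)}.
$$

In both cases $|J_r|\le J/r^2$ with $J=3/h^2$, and $J_r$ can be computed to $O(\log M)$ bits with $\operatorname{polylog}M$ gates. We use no other property of $J_r$.

**Interaction.** The *bare kernel* is $v(x,y)=1/(h|x-y|)$, with $v(x,x)$ a fixed constant times $1/h$. The *plane wave dual kernel* [3], for odd $L$ and a periodic boundary, is

$$
v(x,y)=\frac1{\pi hL}\sum_{\nu\ne0}\frac{e^{2\pi i\nu\cdot(x-y)/L}}{|\nu|^2},\qquad \nu\in\mathbb Z^3,\quad|\nu_c|\le\frac{L-1}2. \tag{3}
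$$

For either kernel $\|D\|\le M^{O(1)}$, with an absolute exponent.

### 2.2 Product formulas and their limitations

The first term of Eq. (1) comes from the largest potential that one electron can feel, which is of order $\eta^{2/3}/h$. Only potential differences drive the dynamics, but the difference across one grid step can still be of order $\eta^{1/3}/h$. One further difference leaves a logarithm. This suggests looking for an algorithm that is sensitive only to how much the hop of one electron changes the energy cost of the hop of another.

To measure this, define for a function $f$ on the grid

$$
\|f\|_*=\max\sum_j|f(x_j)|,
$$

where the maximum is over lists of at most $\eta$ sites in which no site occurs more than twice. Functions are extended by zero behind a wall, so translations never increase $\|f\|_*$.

For a hop $x\to x'$ with displacement in $\mathcal D$, let $\varphi_{x,x'}(y)=v(x',y)-v(x,y)$. For a signed unit vector $e$, let $\nabla_e\varphi(y)=\varphi(y+e)-\varphi(y)$, set to zero if the step crosses a wall. The relevant strength of the interaction is

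$$
B=\max_{x\to x',\ e}\ \|\nabla_e\varphi_{x,x'}\|_*. \tag{4}
$$

It does not depend on the nuclei.

### 2.3 Going beyond product formulas

**Theorem 1.** *Fix $\delta>0$. For each Hamiltonian of Section 2.1 there is a circuit $\mathcal C$ of*

$$
O\!\left((\eta+\zeta)\left[1+t\left(J+\sqrt{JB}\right)\right]M^{\delta}\right)
$$

*one- and two-qubit gates, on $O((\eta+\zeta)\operatorname{polylog}M)$ qubits, such that*

$$
\big\|\,\mathcal C|\psi\rangle|0\rangle-e^{-iHt}|\psi\rangle|0\rangle\big\|\le\epsilon
$$

*for every normalized antisymmetric $\psi$. The implied constants depend on $\delta$.*

Inserting the bounds on $B$ from Appendix B gives the following. We write $M^{o(1)}$ for a factor that is $O(M^\delta)$ for any chosen $\delta>0$.

**Corollary 2.** *Let $\zeta\le\eta$, $h\le1$ and $t\ge1$. The gate count is $tM^{o(1)}$ times*

- **(a)** $\eta h^{-2}$, *for finite differences, with either the bare kernel and hard walls or the kernel (3);*
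- **(b)** $\eta h^{-2}+\eta^{7/6}h^{-3/2}$, *for the plane wave kinetic energy and the kernel (3), which is the plane wave dual Hamiltonian of Refs. [2, 3];*
- **(c)** $\eta h^{-2}+\eta h^{-3/2}\min(L,\sqrt\eta)^{1/2}$, *for the plane wave kinetic energy and the bare kernel, which is the Hamiltonian of Ref. [9].*

None of these exceeds the polynomial part of Eq. (1) by more than a constant factor, since $2\eta^{1/4}h^{-3/2}\le h^{-2}+\eta^{1/2}h^{-1}$. All are polynomially smaller when $1/h\le\eta^{2/3-c}$ for a fixed $c>0$. At fixed density and resolution $L\propto\eta^{1/3}$, which gives the table in Section 1.

The exponent of $\eta$ in (a) is optimal. A circuit with fewer than $\eta/2$ gates leaves some electron register untouched. In an antisymmetric state every register holds the normalized one-electron density matrix, so such a circuit cannot follow any evolution that changes this matrix appreciably.

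Theorem 1 is uniform in $\psi$, so the circuit can replace $e^{-iHt}$ inside phase estimation. Estimating an energy to precision $\epsilon_E$ then has the same cost per run, with $t=1/\epsilon_E$.

### 2.4 Chapter 2 Glossary

| Symbol | Meaning |
|---|---|
| $\eta,\ \zeta$ | Numbers of electrons and nuclei |
| $L,\ N,\ h$ | Grid side, number of sites, spacing |
| $J_r,\ J,\ w$ | Hopping amplitudes, their scale, their range |
| $D$ | Total potential energy |
| $B$ | Second-difference strength of the interaction |
| $M$ | Common bound on the input parameters |

## 3 The simulation algorithm

We describe one time step of length $\tau$. Section 3.1 replaces it by a product of very many small factors. Sections 3.2 and 3.3 construct a cheap unitary, called a *sweep*, that samples this product in superposition. Section 3.4 combines a constant number of sweeps into an approximation of any fixed order $p$. From here on, $C$ and the constants in $O(\cdot)$ may depend on $p$.

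### 3.1 The interaction picture

Call a configuration *hard-core* if no two electrons have the same site and spin. Let $\hat S_i^d$ act as $S_i^d$ when no other electron of the same spin sits at either end of the hop, and as zero otherwise. Put $\hat T_i=\sum_dJ_{|d|}\hat S_i^d$.

The operator $\hat H=D+\sum_i\hat T_i$ preserves the span of the hard-core configurations, and on that span it is the compression of $H$. Antisymmetric states lie in this span and are preserved by $H$, so $\hat H=H$ on them. All norms below refer to the hard-core space, together with any ancillas.

Let $K$ be a power of two. For $0\le s<K$ write $\tau_s=s\tau/K$ and $O(s)=e^{iD\tau_s}Oe^{-iD\tau_s}$. Define

$$
F(\theta)=\prod_s\prod_i\exp\!\big(-i\theta\,\hat T_i(s)/K\big). \tag{5}
$$

In such products the indices increase lexicographically from right to left. We will set $\theta=\tau$ in the end, but the times $\tau_s$ are held fixed when we expand in $\theta$.

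The operator $e^{-iD\tau}F(\tau)$ is the first-order Trotter formula for $\hat H$ with $K$ steps. Hence

$$
\big\|e^{-iD\tau}F(\tau)-e^{-i\hat H\tau}\big\|\le\frac{\tau^2}K\Big(\|D\|+\sum_i\|\hat T_i\|\Big)^2. \tag{6}
$$

The circuit size will depend only on $\log K$, so we can afford a polynomially large $K$.

### 3.2 Private clocks

Each electron $i$ receives $p$ ancilla *blocks*, labeled $\alpha=(i,a)$ with $1\le a\le p$. A block consists of a clock $s\in\{0,\dots,K-1\}$, a selector $b$ and one qubit $z$. We write $|+\rangle$ for the uniform superposition on one block or on all blocks.

The selector chooses a hop. Let $\ell=O(\log M)$ be the least power of two with $2^\ell>w$. The bits of $b$ give an axis $c\in\{1,2,3,4\}$, a level $l\in\{0,\dots,\ell-1\}$ and a length $r\in[2^l,2^{l+1})$, each uniformly. A given pair $(c,r)$ then has probability $\pi_r=1/(4\ell2^l)\ge1/(4\ell r)$.

If $c\le3$ and $r\le w$, put $d_b=re_c$ and $\mu_b=2J_r/\pi_r$. Otherwise put $d_b=0$ and $\mu_b=0$. Then

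$$
|\mu_b|\,|d_b|\le\lambda:=8\ell J,\qquad\sum_{d\in\mathcal D}\frac1{|d|}\le6\ell. \tag{7}
$$

Define Hermitian operators on the electrons and block $\alpha=(i,a)$ by

$$
X_\alpha=\sum_b\mu_b\,|b\rangle\langle b|\otimes\Big(|1\rangle\langle0|_z\otimes\hat S_i^{d_b}+|0\rangle\langle1|_z\otimes\hat S_i^{-d_b}\Big),\qquad g_{\alpha,s}=|s\rangle\langle s|\otimes X_\alpha(s).
$$

Averaging over the block gives

$$
\langle+|g_{\alpha,s}|+\rangle=\hat T_i(s)/K. \tag{8}
$$

For $1\le m\le p$, the *sweep with $m$ copies* is

$$
P_m(\theta)=\prod_s\prod_i\prod_{a\le m}\exp\!\big(-i\theta\,g_{(i,a),s}/m\big). \tag{9}
$$

Once the clocks are fixed, only one factor per block acts. We call it the *event* of that block. A sweep is thus a sequence of $m\eta$ events in the order of their clocks.

### 3.3 A circuit for the sweep

Each event needs the potential created by all other electrons at that moment. Computing it afresh every time would cost order $\eta^2$. A recursion on time intervals avoids this.

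**Lemma 3.** *Suppose $K,\tau,|\theta|\le M^{O(1)}$. For any fixed $c$, each of $P_m(\theta)$ and $e^{-iD\tau}$ can be implemented to error $M^{-c}$ with $O((\eta+\zeta)\operatorname{polylog}M)$ gates and qubits.*

*Proof.* We use Lemma A of Appendix A, which evaluates the potential of $n$ charges at $n$ points with $n\operatorname{polylog}M$ gates. For $e^{-iD\tau}$, one computes $D$ in this way, subtracts the constant self-interaction, applies the phase and uncomputes.

A sweep conserves the clocks, the selectors, the spins and the vectors

$$
y_i=x_i-\sum_{a\le m}z_{(i,a)}\,d_{b(i,a)}.
$$

Replace $x_i$ reversibly by $y_i$. The sweep now changes only the qubits $z$, and electron $i$ is confined to $2^m$ *candidate sites* that stay fixed throughout. The event of block $\alpha=(i,a)$ is the rotation of $z_\alpha$ given by

$$
\exp\!\Big[-i\frac\theta m\,\mu_b\,\chi\,\Big(e^{i\tau_s[\Phi(x^1)-\Phi(x^0)]}|1\rangle\langle0|+\text{h.c.}\Big)\Big]. \tag{10}
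$$

Here $x^0$ and $x^1$ are the positions of electron $i$ for $z_\alpha=0$ and $1$, and $\Phi(x)=U(x)+\sum_{j\ne i}v(x,x_j)$. The flag $\chi$ is $1$ if both sites lie in the grid and hold no other electron of the same spin, and is $0$ otherwise.

First compute the rank of each event by sorting the keys $(s,i,a)$ with a sorting network [19]. Give each electron a *record* containing $y_i$, its spin, its blocks, its ranks and a table with one entry per candidate site.

The procedure $\mathrm{Run}(I)$ applies the events whose ranks lie in an interval $I$ of length $n$, a power of two. It acts on an array of $n$ records, some possibly empty, under two conditions:

- The array contains every electron that has an event in $I$.
- Each table holds the potential and the same-spin occupation produced by the nuclei and by all electrons outside the array.

At the top level $n=O(\eta)$, the array contains all electrons, and the tables are initialized with $U$ by Lemma A.

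If $n=1$, the table supplies $\Phi$ and $\chi$, and we apply Eq. (10) if the rank belongs to an event. If $n>1$, we do the following for each half $I'$ of $I$, the earlier half first.

1. Sort the array so that records with an event in $I'$ come first, and keep the comparator outcomes. These records fit in the first $n/2$ slots.
2. Add to the tables in those slots the potential and occupation produced by the last $n/2$ slots at their present positions, using Lemma A.
3. Call $\mathrm{Run}(I')$ on the first $n/2$ slots.
4. Undo step 2, then step 1.

Steps 1 and 2 establish both conditions for the call. The call changes only qubits $z$ in the first $n/2$ slots. The sort keys, the candidate sites and the positions in the last $n/2$ slots do not depend on those qubits, so step 4 is exact.

The gate count obeys $\mathcal G(n)=2\mathcal G(n/2)+O(n\operatorname{polylog}M)$, so $\mathcal G(n)=O(n\operatorname{polylog}M)$. The workspace obeys the same bound. Finally we uncompute the tables and ranks and restore $x_i$.

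The only errors come from approximating $v$ and rounding the angles in Eq. (10). Taking $O(\log M)$ bits of accuracy makes their sum at most $M^{-c}$. ∎

### 3.4 Combining sweeps to high order

A single sweep has two defects. It entangles the blocks with the electrons, and repeated hops of one electron share too few clocks. We remove the first by phase kicks and the second by extrapolating in $m$.

Let $\hat n=\sum_\alpha(1-|+\rangle\langle+|_\alpha)$ count the blocks outside $|+\rangle$, and let $R=e^{2\pi i\hat n/(p+1)}$. This is a tensor product over blocks and costs $O(\eta\operatorname{polylog}M)$ gates.

**Lemma 4.** *There is a finite product*

$$
W(\theta)=\prod_qR^{j_q}\,P_{m_q}(c_q\theta)^{\pm1}\,R^{-j_q}, \tag{11}
$$

*whose length, signs and parameters depend only on $p$, such that for every hard-core state $\psi$*

$$
W(\theta)|\psi\rangle|+\rangle=F(\theta)|\psi\rangle|+\rangle+O(\theta^{p+1})
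$$

*as power series in $\theta$.*

*Proof.* Write $\log P_m(\theta)=\sum_k\theta^k\Lambda_k^{(m)}$ and $\log F(\theta)=\sum_k\theta^k\Gamma_k$.

**Extrapolation.** Expanding the logarithm of Eq. (9) gives

$$
\Lambda_k^{(m)}=m^{-k}\sum\omega\;g_{(i_1,a_1),s_1}\cdots g_{(i_k,a_k),s_k}. \tag{12}
$$

The sum is over $k$-tuples of indices $(s,i,a)$. The scalar $\omega$ depends only on their relative order, including equalities.

Take the expectation in $|+\rangle$ and fix the $s$ and $i$ indices. All blocks are in the same state, so the summand depends on $(a_1,\dots,a_k)$ only through their order pattern. A pattern with $n$ distinct values occurs $\binom mn$ times, where $1\le n\le k$. Therefore $\langle+|\Lambda_k^{(m)}|+\rangle$ is a polynomial in $1/m$ of degree at most $k-1$. This holds for every $m\ge1$, if we imagine as many blocks as needed.

To find the constant term, split each factor of Eq. (5) into $m$ equal factors. Then $\Gamma_k$ is given by Eq. (12), with the same $\omega$ and with each $g_{(i,a),s}$ replaced by $\hat T_i(s)/K$.

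If $a_1,\dots,a_k$ are distinct, each block occurs once, and by Eq. (8) the expectation makes exactly this replacement. The other tuples contribute $O(1/m)$ as $m\to\infty$ with everything else fixed. So the constant term is $\Gamma_k$.

Choose rational numbers $\beta_1,\dots,\beta_p$ with $\sum_m\beta_m=1$ and $\sum_m\beta_mm^{-r}=0$ for $1\le r<p$. This is a Vandermonde system. Then

$$
\sum_{m=1}^p\beta_m\langle+|\Lambda_k^{(m)}|+\rangle=\Gamma_k\qquad(k\le p). \tag{13}
$$

**Decoupling.** Each term of Eq. (12) acts on at most $k\le p$ blocks. Hence $\Lambda_k^{(m)}|\psi\rangle|+\rangle$ is supported on $0\le\hat n\le p$, where the average of $R^j$ over $0\le j\le p$ projects onto $\hat n=0$. Define

$$
\mathcal Z(\theta)=\sum_{k=1}^p\theta^k\sum_{m=1}^p\frac{\beta_m}{p+1}\sum_{j=0}^pR^j\Lambda_k^{(m)}R^{-j}.
$$

By Eq. (13), $\mathcal Z(\theta)|\psi\rangle|+\rangle=\sum_{k\le p}\theta^k\,\Gamma_k|\psi\rangle|+\rangle$ for every $\psi$. Thus $e^{\mathcal Z(\theta)}$ agrees with $F(\theta)$ on these states through order $p$.

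**Synthesis.** It remains to write $e^{\mathcal Z(\theta)}$ in the form (11) through order $p$. Let $\mathfrak g$ be the free real Lie algebra on symbols $Y_{m,j,k}$ of degree $k$, modulo terms of degree above $p$. Let $\mathcal S$ be the subgroup of $\exp\mathfrak g$ generated by the elements $\exp(\sum_kc^kY_{m,j,k})$ with $c\in\mathbb R$. We claim that $\mathcal S=\exp\mathfrak g$.

Modulo $[\mathfrak g,\mathfrak g]$ the group law is addition. For fixed $m$ and $j$, the generators trace the curve $(c,c^2,\dots,c^p)$. Its $k$-th finite difference with step $c$ has first $k-1$ coordinates zero and $k$-th coordinate $k!\,c^k$. Using both signs and correcting one coordinate at a time, we reach all of $\mathbb R^p$. So $\mathcal S$ matches every element of $\exp\mathfrak g$ modulo $[\mathfrak g,\mathfrak g]$.

Let $\mathfrak g^{(r)}$ denote the lower central series. Products of nested group commutators of $r$ elements of $\mathcal S$ then match every element of $\exp\mathfrak g^{(r)}$ modulo $\mathfrak g^{(r+1)}$. Correcting the error for $r=2,\dots,p$ in turn proves the claim.

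Apply the claim to $\exp\big(\sum_{m,j,k}\beta_mY_{m,j,k}/(p+1)\big)$, and substitute $Y_{m,j,k}\mapsto\theta^kR^j\Lambda_k^{(m)}R^{-j}$. The generators become $R^jP_m(c\theta)R^{-j}$ modulo $\theta^{p+1}$, which gives Eq. (11). Only rational operations and real roots were used, so the $c_q$ are computable constants. ∎

One time step of the algorithm is $e^{-iD\tau}W(\tau)$.

### 3.5 Chapter 3 Glossary

| Symbol | Meaning |
|---|---|
| $\tau,\ p$ | Time step and order |
| $K,\ \tau_s$ | Number of clock values and their times |
| $F$ | Fine Trotter product in the interaction picture |
| $\alpha=(i,a)$ | Block $a$ of electron $i$ |
| $\ell,\ \lambda$ | Number of length scales, and $8\ell J$ |
| $P_m,\ R,\ W$ | Sweep, phase kick, and their order-$p$ combination |

## 4 Error and computational complexity

Lemma 4 says that the low orders cancel, but not how small $\tau$ must be. Section 4.1 reduces the error to nested commutators. Sections 4.2 and 4.3 bound them in terms of $J$ and $B$, and Section 4.4 proves Theorem 1.

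### 4.1 Reduction to nested commutators

Write

$$
Y(\theta)=F(\theta)^\dagger W(\theta)=e^{-i\theta G_n}\cdots e^{-i\theta G_1},\qquad n=O(K\eta).
$$

Each $G_\gamma$ is either $-\hat T_i(s)/K$ or a bounded real multiple of $R^jg_{\alpha,s}R^{-j}$. Let $\|\cdot\|_1$ be the sum of the absolute values of a vector's entries, and put

$$
\mathcal A=\max_\Xi\sum_{\gamma_0,\dots,\gamma_p}\big\|[G_{\gamma_p},\dots[G_{\gamma_1},G_{\gamma_0}]\dots]\,|\Xi\rangle\big\|_1.
$$

Here $\Xi$ ranges over hard-core computational basis states of the electrons and blocks.

**Lemma 5.** *For normalized hard-core $\psi$, we have $\|(W(\tau)-F(\tau))|\psi\rangle|+\rangle\|\le n\,\tau^{p+1}\mathcal A$.*

*Proof.* Put $G(u)=G_\gamma$ for $\gamma-1<u\le\gamma$. Let $Y_u$ solve $\partial_uY_u=-i\theta G(u)Y_u$ with $Y_0=1$. Then

$$
\partial_\theta Y=-iYA(\theta),\qquad A(\theta)=\int_0^nY_u^\dagger G(u)Y_u\,du.
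$$

Apply $\partial_u(Y_u^\dagger OY_u)=i\theta Y_u^\dagger[G(u),O]Y_u$ a total of $p$ times. This writes $A(\theta)$ as a polynomial in $\theta$ of degree less than $p$, plus the remainder

$$
(i\theta)^p\int_0^n du_p\;Y_{u_p}^\dagger\left(\int_{n>u_0>\dots>u_p}[G(u_p),\dots[G(u_1),G(u_0)]\dots]\,du_0\cdots du_{p-1}\right)Y_{u_p}.
$$

Let $\Psi=|\psi\rangle|+\rangle$. Lemma 4 gives $A(\theta)\Psi=iY^\dagger\partial_\theta Y\,\Psi=O(\theta^p)$, so the polynomial annihilates $\Psi$.

The operator in parentheses is a combination of nested commutators with coefficients in $[0,1]$. It is Hermitian or anti-Hermitian, so its norm is at most its largest absolute column sum, which is at most $\mathcal A$. Hence $\|A(\theta)\Psi\|\le n\theta^p\mathcal A$. Integrating over $0\le\theta\le\tau$ proves the lemma. ∎

### 4.2 Commutators of elementary moves

A basis state of one electron together with its blocks is denoted $\xi$. A *move* of electron $i$ is a product operator

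$$
E=|\xi'\rangle\langle\xi|_i\otimes\bigotimes_{j\ne i}u_E(x_j,\sigma_j).
$$

The states $\xi$ and $\xi'$ have the same spin $\sigma$, and their sites $x$ and $x'$ differ by $d_E\in\mathcal D$. The diagonal factor is

$$
u_E(y,\sigma')=\begin{cases}0&\text{if }\sigma'=\sigma\text{ and }y\in\{x,x'\},\\ e^{i\tau_s\varphi_{x,x'}(y)}&\text{otherwise,}\end{cases}
$$

for some $s$. Each $G_\gamma$ is a linear combination $\sum c_EE$ of moves. The nuclear potential enters only through the phase of $c_E$.

For every $i$ and $\xi$, summing over the terms of all the $G_\gamma$ together gives

$$
\sum_{E\text{ moves electron }i\text{ from }\xi}|c_E|\,|d_E|\le C\lambda. \tag{14}
$$

For the factors of $F$ this follows from $|J_r|\le J/r^2$ and Eq. (7). For a sweep, a basis state of block $\alpha$ selects one clock value and one hop, with $|\mu_b||d_b|\le\lambda$. Conjugation by $R^j$ costs a factor of at most $9$, because on one block $R^{\pm j}$ has absolute column sums at most $3$. The numbers of sweeps and of blocks per electron depend only on $p$.

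For moves $E$ from $x$ to $x'$ and $E'$ from $y$ to $y'$, define the symmetric coupling

$$
\kappa(E,E')=\tau\,\big|\varphi_{x,x'}(y')-\varphi_{x,x'}(y)\big|+2\cdot\mathbf 1\big[\{x,x'\}\cap\{y,y'\}\ne\emptyset\big].
$$

For either spin $\sigma'$,

$$
|u_E(y',\sigma')-u_E(y,\sigma')|\le\kappa(E,E'). \tag{15}
$$

In a sequence of moves $E_0,\dots,E_k$, call an index $a\ge1$ *new* if $E_a$ moves an electron that no earlier move in the sequence does. Otherwise call it *old*. A *path* is an ordered list of moves of one electron, each starting in the state where the preceding one ends.

**Lemma 6.** *The commutator $[E_k,\dots[E_1,E_0]\dots]$ is a sum of terms, one for each choice of left or right multiplication at the old indices. Such a choice orders the moves of each electron. The term vanishes unless these ordered moves form paths. If they do, it equals*

$$
c\ \bigotimes_{i\text{ moved}}|\xi_i^{\rm end}\rangle\langle\xi_i^{\rm start}|\ \otimes\bigotimes_{j\text{ unmoved}}\ \prod_{a=0}^ku_{E_a}(x_j,\sigma_j),\qquad|c|\le\prod_{a\text{ new}}\ 2\sum_{b<a}\kappa(E_b,E_a). \tag{16}
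$$

*Proof.* We use induction on $k$, the case $k=0$ being immediate. Let $O$ be a term for $E_0,\dots,E_{k-1}$, with scalar $c$, and put $u=\prod_{b<k}u_{E_b}$.

If $k$ is old, keep $E_kO$ and $-OE_k$ as separate terms. Each either vanishes or extends one path at one end. The scalar is multiplied by a sign and by values of $u_{E_k}$, which have modulus at most one.

If $k$ is new, let $E_k$ move its electron from $y$ to $y'$. Then $E_kO$ and $OE_k$ are multiples of the same product operator of the form (16). Suppressing spins, their scalars are

$$
c\,u(y)\prod_iu_{E_k}(x_i^{\rm end})\qquad\text{and}\qquad c\,u(y')\prod_iu_{E_k}(x_i^{\rm start}),
$$

where $i$ runs over the electrons moved earlier. All the factors multiplying $c$ have modulus at most one. The two scalars therefore differ by at most $|c|$ times

$$
\sum_{b<k}|u_{E_b}(y')-u_{E_b}(y)|+\sum_i|u_{E_k}(x_i^{\rm end})-u_{E_k}(x_i^{\rm start})|.
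$$

Telescope the second sum along the paths. By Eq. (15), each sum is at most $\sum_{b<k}\kappa(E_b,E_k)$. ∎

This is where the field drops out. It makes the phases of the moves oscillate rapidly, but those phases are common to $E_kO$ and $OE_k$.

### 4.3 Summing over electrons

**Lemma 7.** $\mathcal A\le C\eta\,[\lambda\ell(1+\tau B)]^{p+1}$.

*Proof.* Fix $\Xi$, expand each $G_\gamma$ into moves, and apply Lemma 6. A term maps $|\Xi\rangle$ to a multiple of one basis state. It vanishes unless each path starts at the state $\Xi_i$ of its electron.

Group the contributions by *pattern*. A pattern consists of the partition of $\{0,\dots,p\}$ according to the electron moved, the left and right choices, and for each new $a$ a parent $b<a$ chosen from the sum in Eq. (16). The number of patterns depends only on $p$.

For a fixed pattern we must sum over one electron and one path for each class of the partition. Drop the requirement that the electrons be distinct. Each parent belongs to a class introduced earlier, so we can sum the classes in reverse order of introduction.

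By Eq. (14), the class containing $E_0$ contributes at most $\eta(C\lambda)^q$ if it has $q$ moves. For every other class it suffices to prove that, for a fixed move $E$ and $1\le r\le q\le p$,

$$
\sum_j\ \sum_{\substack{\text{paths }E'_1,\dots,E'_q\\ \text{from }\Xi_j}}\kappa(E,E'_r)\prod_{a=1}^q|c_{E'_a}|\le C\,[\lambda\ell(1+\tau B)]^q. \tag{17}
$$

Let $E$ go from $x$ to $x'$, write $\varphi=\varphi_{x,x'}$, and set

$$
f(y)=\max_d\frac{\kappa(E,\,y\to y+d)}{|d|},
$$

with the maximum over hops available at $y$. Splitting a hop into unit steps gives

$$
f(y)\le2\cdot\mathbf 1[y\in\{x,x'\}]+2\sum_{d\in\mathcal D}\frac{\mathbf 1[y+d\in\{x,x'\}]}{|d|}+\tau\sum_e\sum_{k=0}^{w-1}\frac{|\nabla_e\varphi(y+ke)|}{k+1}.
$$

The indicator of two sites has $\|\cdot\|_*\le4$. Equations (4) and (7) then give

$$
\|f\|_*\le8+48\ell+6\ell\tau B.
$$

To account for the moves before $E'_r$, put

$$
f_r(y)=\sum_{d_1,\dots,d_{r-1}\in\mathcal D}\frac{f(y+d_1+\dots+d_{r-1})}{|d_1|\cdots|d_{r-1}|},\qquad\text{so that}\qquad\|f_r\|_*\le(6\ell)^{r-1}\|f\|_*.
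$$

Every path starting at the site $x_j$ satisfies $\kappa(E,E'_r)\le f_r(x_j)\prod_a|d_{E'_a}|$. By Eq. (14), the sum over paths in Eq. (17) is at most $(C\lambda)^qf_r(x_j)$.

Since $\Xi$ is hard-core, no site occurs more than twice among the $x_j$. Hence $\sum_jf_r(x_j)\le\|f_r\|_*$, which proves Eq. (17). The class sizes add up to $p+1$, and the lemma follows. ∎

### 4.4 The total cost

*Proof of Theorem 1.* We may assume $\delta\le1$ and $t>0$. Use

$$
r=\left\lceil t\left(J+\sqrt{JB}\right)M^{\delta/2}\right\rceil
$$

steps of length $\tau=t/r$. Then $\tau J(1+\tau B)\le2M^{-\delta/2}$, and so

$$
\tau\lambda\ell(1+\tau B)\le16\,\ell^2M^{-\delta/2}=O(M^{-\delta/4}).
$$

Choose $K$ so that $r$ times the bound (6) is at most $\epsilon/3$. Both $r$ and $K$ are at most $M^{O(1)}$, with absolute exponents that do not depend on $p$.

The circuit prepares $|+\rangle$ with Hadamard gates, applies $e^{-iD\tau}W(\tau)$ a total of $r$ times, and undoes the Hadamard gates. The ideal state after each step is an antisymmetric state tensored with $|+\rangle$. Errors therefore add, and the blocks never need to be reset.

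By Lemmas 5 and 7, replacing $F$ by $W$ contributes in total

$$
O\!\left(rK\eta^2M^{-\delta(p+1)/4}\right).
$$

For a sufficiently large $p=O(1/\delta)$ this is $O(M^{-2})$. It is at most $\epsilon/3$ once $M$ exceeds a constant depending on $\delta$. We may assume this, because $M$ is only an upper bound.

Finally, choose the accuracy in Lemma 3 so that rounding contributes at most $\epsilon/3$. Each step uses a constant number of sweeps and kicks, and hence $O((\eta+\zeta)\operatorname{polylog}M)$ gates. Multiplying by $r$ gives the stated count. ∎

### 4.5 Chapter 4 Glossary

| Symbol | Meaning |
|---|---|
| $G_\gamma$ | Generators of the factors of $F^\dagger W$ |
| $\mathcal A$ | Column-sum bound on their nested commutators |
| $E,\ u_E$ | A move, and its factor on each other electron |
| $\kappa$ | Coupling between two moves |
| $\Xi$ | Hard-core basis state, including the blocks |

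## 5 Summary and outlook

On a finite-difference grid, the unscreened Coulomb interaction can be simulated with the same exponent of system size as a short-range one. No assumption of neutrality, screening, low energy or uniform density is needed, and no quantum random access memory is used. For the plane wave dual Hamiltonian, the exponent falls to $7/6$.

The result has limits. We have not reached linear scaling for the plane wave kinetic energy, whose longest hops change the field throughout the cell and so enlarge $B$. The term $\eta h^{-2}$ of Eq. (1) is unchanged, and the method of Ref. [5] remains cheaper when $N\gg\eta^7$ at fixed density. The theorem concerns the discretized Hamiltonian, so basis set error [20] and the preparation of an initial state must be accounted for separately.

The construction is also asymptotic. We have not optimized the length of the product (11), and we claim no advantage at present system sizes. The sweep is sequential, so it does not give the sublinear depth of Ref. [10]. Short explicit formulas for small $p$, a parallel sweep, and an extension to atomic orbitals are natural next steps.

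## Appendix A. Coulomb sums in a circuit

**Lemma A.** *Fix $c$. For each kernel there is a function $\tilde v$ with $|\tilde v-v|\le M^{-c}$ and the following property. Given $n\le M^{O(1)}$ targets $x_i$, and $n$ sources $y_j$ with integer weights $|q_j|\le M$, a reversible circuit of $n\operatorname{polylog}M$ gates computes all the sums $\sum_jq_j\tilde v(x_i,y_j)$ exactly. Sources may be grid points or nuclear positions. The same holds, without approximation, for the kernel $\mathbf 1[x=y]$.*

*Proof.* We first construct

$$
\tilde v(x,y)=\sum_r\mathbf 1[x-y\in\mathcal B_r]\,f_r(x)\,g_r(y) \tag{18}
$$

with $\operatorname{polylog}M$ terms. Each $\mathcal B_r$ is an axis-parallel box, and $f_r,g_r$ are fixed-point functions computable with $\operatorname{polylog}M$ gates. The kernel $\mathbf 1[x=y]$ already has this form.

**Bare kernel.** Cut the range of each coordinate of $x-y$ into $\{0\}$ and the intervals $\pm[2^l,2^{l+1})$. This gives $O(\log^3M)$ boxes. On each box other than the origin, $|x-y|^2$ lies in some interval $[A,4A]$. The binomial series for the inverse square root about $5A/2$ converges there with ratio $3/5$. Truncate it after $O(\log M)$ terms and expand into monomials in $x$ and $y$.

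**Plane wave dual kernel.** Approximate $1/|\nu|^2$ in the same way by polynomials on boxes in $\nu$. Then $v$ is approximated by a combination of $\operatorname{polylog}M$ products of three one-dimensional sums

$$
\sum_{\nu_0\le\nu<\nu_1}\nu^kz^\nu,\qquad z=e^{2\pi iu/L},\qquad k\le\operatorname{polylog}M,
$$

where $u$ is a coordinate of $x-y$. For $u\in L\mathbb Z$ such a sum is a constant. Otherwise, applying $(z\,d/dz)^k$ to the geometric sum gives

$$
z^{\nu_0}Q_0\!\Big(\frac1{1-z}\Big)+z^{\nu_1}Q_1\!\Big(\frac1{1-z}\Big),
$$

with polynomials $Q_0,Q_1$ of degree at most $k+1$.

The powers $z^{\nu_0}$ and $z^{\nu_1}$ factor into a function of $x$ times a function of $y$. As a function of $u$, the quantity $1/(1-z)$ has poles only on $L\mathbb Z$. Cut the remaining values of $u$ into $O(\log M)$ intervals, each no longer than its distance from $L\mathbb Z$. On each interval the Taylor series about the midpoint converges geometrically. Truncating, expanding into monomials and taking real parts gives Eq. (18).

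For both kernels, all coefficients and factors are at most $2^{\operatorname{polylog}M}$ in modulus. Polylogarithmically many terms and bits therefore give the required accuracy.

**Summation.** For each $r$ we need the total of $q_jg_r(y_j)$ over the sources in each box $x_i-\mathcal B_r$. Such a box is a disjoint union of dyadic boxes. These come in $O(\log^3M)$ shapes, with at most eight of each shape.

For one shape, label each source by the dyadic box containing it, and label each of the at most $8n$ queries by its own dyadic box. Sort all items by label with Batcher's network [19], placing sources first in ties. One pass with a running sum, restarted at each new label, answers all the queries. Then undo the sort.

All wiring is fixed and the arithmetic is exact. Copying the results and running the computation backwards clears the workspace. ∎

## Appendix B. Second differences of the kernels

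Here $\log L$ stands for $\log(2L)$. We use $\eta\le2L^3$.

**Lemma B.**

1. *For the bare kernel with hard walls, $B=O(w\log L/h)$.*
2. *For the bare kernel with periodic hopping, $B=O(\min(L,\sqrt\eta)/h)$.*
3. *For the kernel (3), $B=O(\min(w\log^4L,\ \eta^{1/3}\log^3L)/h)$.*

*Proof.* **Bare kernel.** Let $\rho=|x-y|$. For unit steps that do not cross the boundary, first differences of $v$ are $O(h^{-1}(1+\rho)^{-2})$ and second differences are $O(h^{-1}(1+\rho)^{-3})$. Packing two electrons per site around $x$ gives

$$
\|(1+\rho)^{-2}\|_*=O(\eta^{1/3}),\qquad\|(1+\rho)^{-3}\|_*=O(\log L).
$$

A hop consists of at most $w$ unit steps, which proves part 1.

For part 2, bound $\nabla_e\varphi_{x,x'}$ by two first differences. Steps inside the box contribute $O(\eta^{1/3}/h)$. Steps across the boundary start on a single face and contribute $O(h^{-1}(1+\rho_\perp)^{-1})$ each, where $\rho_\perp$ is the distance projected onto that face. Packing in two dimensions bounds their sum by $O(\min(L,\sqrt\eta)/h)$.

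**Plane wave dual kernel.** Regard $v$ as a function of $x-y$, and use $|\nu|^{-2}=\int_0^\infty e^{-a|\nu|^2}da$. Take a difference of total order $q\in\{1,2\}$, with order $k_c$ along axis $c$. It removes the term $\nu=0$, so up to a sign and a translation it equals

$$
\frac1{\pi hL}\int_0^\infty\prod_{c=1}^3\vartheta_{a,k_c}(x_c)\,da,\qquad\vartheta_{a,k}(x)=\sum_{|\nu|<L/2}(e^{2\pi i\nu/L}-1)^ke^{-a\nu^2}e^{2\pi i\nu x/L}.
$$

For $a\le1$ put $\rho=\max(1,L\sqrt a)$. The Fourier coefficients of $\vartheta_{a,k}$, extended by zero, have total variation $O(\rho^{-k})$ and absolute sum $O(L\rho^{-k-1})$. Summation by parts gives $|\vartheta_{a,k}(x)|=O(L\rho^{-k}/(1+|x|))$ for $|x|<L/2$. Hence

$$
\|\vartheta_{a,k}\|_1=O(L\rho^{-k}\log L),\qquad\|\vartheta_{a,k}\|_\infty=O(L\rho^{-k-1}).
$$

Now use $\|f\|_*\le\min(2\|f\|_1,\eta\|f\|_\infty)$, and $da=2\rho\,d\rho/L^2$ for $a\ge L^{-2}$. The range $a\le1$ contributes at most a constant times

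$$
\frac1h\left[\log^3L+\int_1^L\rho^{1-q}\min\!\left(\log^3L,\ \eta\rho^{-3}\right)d\rho\right].
$$

This is $O(\log^4L/h)$ for $q=2$ and $O(\eta^{1/3}\log^3L/h)$ for $q=1$.

The range $a>1$ gives a function bounded by $O(L^{-q-1}/h)$. Its norm $\|\cdot\|_*$ is $O(\eta L^{-q-1}/h)$, which is within the same bounds.

Finally, $\nabla_e\varphi_{x,x'}$ is a sum of at most $w$ second differences, and it is also a sum of two first differences. This proves part 3. ∎
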